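\documentclass[11pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\kk}{\mathbb K}
\newcommand{\FF}{\mathbb F}
\newcommand{\p}{\mathfrak p}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cP}{\mathcal P}

\title[Toric Ideals of Representable Matroids and Polymatroids]{Quadratic Generation of Toric Ideals of Representable Matroids and Polymatroids}
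\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $I\subseteq\kk[x_1,\ldots,x_n]$ be a polymatroidal ideal whose polymatroid is representable over some field, of any characteristic. We prove that the toric ideal of $I$ is generated by quadratic binomials. Thus White's quadratic generation conjecture holds for every representable matroid, and in particular for every binary matroid. The proof places the supermodular prime intersection of a matroid inside a Koszul complex. It rests on a vanishing theorem for top cycles in the lattice of flats of the dual of a matroid union. It follows that the Rees algebra of $I$ is defined by quadrics, and that the ideal of any torus orbit closure in a Grassmannian is generated in degree at most two. We also show that the theorem fails for the joint toric ideal of a binary matroid and one of its quotients.
\end{abstract}

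\maketitle

\section{Introduction}

Each power of a polymatroidal ideal has a linear resolution, but the relations that govern all the powers at once are much less well understood. Let $\kk$ be a field and $S=\kk[x_1,\ldots,x_n]$. Let $I\subseteq S$ be a polymatroidal ideal generated in degree $d\ge1$, with minimal monomial generating set $\cG(I)$. Put $u(F)=\sum_{i\in F}u_i$ and $\rk_I(F)=\max\{u(F):x^{\mathbf u}\in\cG(I)\}$. Then $\cG(I)$ consists of the monomials $x^{\mathbf u}$ of degree $d$ with $u(F)\le\rk_I(F)$ for all $F\subseteq[n]$; see \cite{HerzogHibi}. The \emph{toric ideal} of $I$ is the kernel of
\[
\kk[y_w:w\in\cG(I)]\longrightarrow S,\qquad y_w\longmapsto w.
\]
The toric ideal of a matroid is that of its basis ideal.

White \cite{White} conjectured in 1980 that the toric ideal of every matroid is generated by quadrics. Herzog and Hibi \cite{HerzogHibi} extended the problem to discrete polymatroids. Two stronger forms were disproved in 2026. The toric ideal of the Fano matroid has no quadratic Gr\"obner basis \cite{BCLLM,DFMR}, and symmetric exchange binomials do not always generate \cite{Larson}. Neither result decides quadratic generation, which is what we mean by White's conjecture.

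The conjecture is known for graphic matroids \cite{Blasiak}, certain frame matroids \cite{McGuinness}, matroids of rank three \cite{Kashiwabara}, lattice path matroids \cite{Schweig}, sparse paving and paving matroids \cite{Bonin,YuYuen}, strongly base orderable matroids \cite{LasonMichalek}, and transversal polymatroids \cite{Conca}. For arbitrary matroids it holds up to saturation \cite{LasonMichalek}, and the degrees of the generators are bounded in terms of the rank \cite{Lason}. See also the recent preprint \cite{Ercan}. We know of no earlier proof for binary matroids.

We call $I$ \emph{representable over a field $\FF$} if there are subspaces $V_1,\ldots,V_n$ of an $\FF$-vector space with $\rk_I(F)=\dim\sum_{i\in F}V_i$ for all $F$. The field $\FF$ is unrelated to $\kk$.

\begin{theorem}\label{thm:1}
Let $I\subseteq S$ be a polymatroidal ideal that is representable over some field. Then the toric ideal of $I$ is generated by quadratic binomials. In particular, White's conjecture holds for every representable matroid.
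\end{theorem}

Theorem~\ref{thm:1} follows from a statement in linear algebra. Suppose that a finite family of vectors is partitioned into bases. A \emph{move} replaces two of these bases by two bases with the same union.

\begin{theorem}\label{thm:2}
Let $(v_e)_{e\in E}$ be a finite family in a vector space $V$ over an arbitrary field. Any two partitions of $E$ into bases of $V$ are connected by a sequence of moves.
\end{theorem}

Our starting point is the representation
\begin{equation}\label{eq:1}
I=\bigcap_{F\subseteq[n]}(x_i:i\in F)^{\tau(F)},\qquad \tau(F)=d-\rk_I([n]\setminus F),
\end{equation}
of Herzog and Vladoiu \cite{HerzogVladoiu}. Ahmed and Namiq \cite{AhmedNamiq} recently used it to determine the regularity of all symbolic powers of $I$. They bound homology by the length of a chain along which a supermodular function increases. We use an exterior version of \eqref{eq:1} inside a Koszul complex. There a chain length bound of the same kind gives a linear form of the matroid intersection theorem, Proposition~\ref{prop:1}. Theorem~\ref{thm:2} needs vanishing in one more homological degree, where chains do exist. This is supplied by Theorem~\ref{thm:3}.

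The argument runs as follows. Suppose that $E$ is a disjoint union of $m\ge3$ bases, and fix a class of partitions connected by moves. Let $f(B)$ be $1$ if $B$ occurs in a partition of this class, and $0$ otherwise. By induction on $m$, as in \cite{Blasiak}, the function $f$ is constant on each partition. We study the alternating function $\eta(B)=f(B)\det(v_B)$ on those $B$ whose complement splits into $m-1$ bases. These sets are the bases of a matroid $N$. Proposition~\ref{prop:1} shows that $\eta$ behaves like a multilinear form when at most two of its arguments vary. Theorem~\ref{thm:4} then shows that $\eta$ is the restriction of an alternating form on $V$. Such a form is a multiple of the determinant, so there is only one class.

Several of our tools have antecedents. The filtered Koszul complex is the linear algebra, in Klyachko's description \cite{Klyachko}, of the tautological bundles of a represented matroid \cite{BEST}, whose cohomology was studied by Eur \cite{Eur}. Proposition~\ref{prop:1} is an exterior counterpart of the decompositions of products of linear ideals in \cite{ConcaHerzog,ConcaTsakiris}. We do not use these results in the proof of Theorem~\ref{thm:2}. Beyond elementary matroid theory and homological algebra, that proof needs only the matroid union theorem.

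There are three further sections. Section~\ref{sec:1} proves the vanishing theorem. Section~\ref{sec:2} constructs a double complex and derives Proposition~\ref{prop:1} and Theorem~\ref{thm:4}. Section~\ref{sec:3} proves Theorems~\ref{thm:1} and~\ref{thm:2}, applies them to Rees algebras and torus orbit closures, and closes with the example in Proposition~\ref{prop:3}.

\section{Tight pairs and flag cycles}\label{sec:1}

Let $\FF$ be a field, let $N$ be a matroid on a finite set $E$ with rank function $\rho$, and let $L\subseteq\FF^E$ be a subspace. Put $Q=\FF^E/L$, and let $\ell_e\in Q$ be the image of the $e$th unit vector. For $Y\subseteq E$, set
\[
L_Y=L\cap\FF^Y,\qquad Q_Y=\operatorname{span}(\ell_e:e\in Y).
\]
Thus $\dim L_Y+\dim Q_Y=|Y|$. Let $R=\Sym Q$, and let $\p_Y\subseteq R$ be the ideal generated by $Q_Y$. We put $\p_Y^j=R$ for $j\le0$.

Fix an integer $q\ge2$. We call the pair $(N,L)$ \emph{tight} if
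\begin{equation}\label{eq:2}
\rho(Y)\le|Y|-q\dim L_Y\quad\text{for all }Y\subseteq E,\quad\text{with equality when $Y$ is a flat of $N$.}
\end{equation}
The \emph{contraction} of $(N,L)$ by a flat $F$ is the pair $(N/F,L/L_F)$, where $L/L_F$ is identified with the projection of $L$ to $\FF^{E\setminus F}$. Its matroid is loopless and its quotient space is $Q/Q_F$. Since $(L/L_F)_Y=L_{Y\cup F}/L_F$, a contraction of a tight pair is tight. We identify the flats of $N/F$ with the flats of $N$ containing $F$.

For the rest of this section, $(N,L)$ is tight and $N$ is loopless of rank $a\ge1$. Flats of rank one and two are called \emph{points} and \emph{lines}. A \emph{flag} is a chain $Y_1\subsetneq\cdots\subsetneq Y_a=E$ of flats with $\rho(Y_j)=j$. A \emph{flag cycle of degree $d$} is a function $c$ from flags to $R_d$ such that
\begin{equation}\label{eq:3}
\sum_{Y_j}c(Y_1,\ldots,Y_j,\ldots,Y_a)=0
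\end{equation}
for each $1\le j\le a-1$ and each choice of the other members of the flag.

\begin{example}\label{ex:1}
Let $N=U_{2,4}$ and let $L$ be spanned by $(1,1,1,1)$. This pair is tight with $q=2$. If $\FF$ has characteristic two, then $c(\{e\},E)=\ell_e^2$ is a nonzero flag cycle of degree two.
\end{example}

The following vanishing theorem is the combinatorial core of the paper.

\begin{theorem}\label{thm:3}
Assume $a\ge3$. Let $c$ be a flag cycle of degree $a$ such that
\[
c(Y_1,\ldots,Y_a)\in\p_{Y_1}^2\cap\p_{Y_2}^3
\]
for every flag. Then $c=0$.
\end{theorem}

The proof has three steps. We first count the linear relations among the spaces $Q_P$ attached to points. The count shows that lines with four or more points are scarce. We can therefore contract a point lying on at most one such line and argue by induction.

For a set $\cA$ of points, let
\[
Z(\cA)=\ker\Bigl(\bigoplus_{P\in\cA}Q_P\longrightarrow Q\Bigr),\qquad z(\cA)=\dim Z(\cA).
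\]
If $Y$ is the union of the members of $\cA$, then $\dim L_Y=\sum_{P\in\cA}\dim L_P+z(\cA)$. Every point satisfies $|P|-q\dim L_P=1$. Hence \eqref{eq:2} becomes
\begin{equation}\label{eq:4}
\rho(Y)\le|\cA|-q\,z(\cA),\quad\text{with equality when $Y$ is a flat.}
\end{equation}

\begin{lemma}\label{lem:1}
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $|\cA|\le3$, then the sum $\sum_{P\in\cA}Q_P$ is direct.
\item The sum $\sum_PQ_P\otimes Q_P\subseteq Q\otimes Q$, taken over all points, is direct.
\end{enumerate}
\end{lemma}

\begin{proof}
Two distinct points have a union of rank two. Thus \eqref{eq:4} gives $q\,z(\cA)\le1$ when $|\cA|\in\{2,3\}$, which proves (i).

For (ii), suppose that $\sum_{P\in\cA}\theta_P=0$, where $\cA\ne\emptyset$ and $0\ne\theta_P\in Q_P\otimes Q_P$. Write $\theta_P=\sum_ju_{P,j}\otimes u'_{P,j}$, where each of the families $(u_{P,j})_j$ and $(u'_{P,j})_j$ is linearly independent in $Q_P$. Let $\kappa\ge|\cA|$ be the total number of terms. Let $U$ and $U'$ be the matrices whose $\kappa$ columns are the $u_{P,j}$ and the $u'_{P,j}$. Both have rank at least $\kappa-z(\cA)$. Since $U(U')^{\mathsf T}=0$, their ranks add up to at most $\kappa$. Hence $|\cA|\le\kappa\le2z(\cA)$, contrary to \eqref{eq:4}.
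\end{proof}

\begin{lemma}\label{lem:2}
Let $\cP$ be a set of points, and call a line \emph{thick} if it contains at least four members of $\cP$. If a thick line exists, then at least four members of $\cP$ lie on exactly one thick line.
\end{lemma}

\begin{proof}
Given distinct lines $Y^1,\ldots,Y^k$, let $\cA_i$ be the set of all points on $Y^i$, and let $\cA=\bigcup_i\cA_i$. By \eqref{eq:4},
\[
|\cA_i|=2+q\,z(\cA_i).
\]
We claim that the sum of the subspaces $Z(\cA_i)\subseteq Z(\cA)$ is always direct.

Take a counterexample with $k$ minimal, so $k\ge2$. Let $D$ be the kernel of $\bigoplus_iZ(\cA_i)\to Z(\cA)$ and put $t=\dim D\ge1$. By minimality, each projection $D\to Z(\cA_i)$ is injective. Let $\cB_i\subseteq\cA_i$ consist of the points that also lie on another of the $k$ lines. A component at a point outside $\cB_i$ cannot cancel, so the image of $D$ lies in $Z(\cB_i)$. Thus $z(\cB_i)\ge t$. In particular $|\cB_i|\ge2$, and \eqref{eq:4} gives $|\cB_i|\ge2+qt$. Now
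\[
|\cA|\le\sum_i\bigl(|\cA_i|-\tfrac12|\cB_i|\bigr),\qquad z(\cA)\ge\sum_iz(\cA_i)-t.
\]
It follows that
\[
|\cA|-q\,z(\cA)\le2k-\tfrac k2(2+qt)+qt=k-(k-2)\tfrac{qt}2\le2.
\]
The union of two distinct lines has rank at least three, so this contradicts \eqref{eq:4}. The claim follows.

Now let $Y^1,\ldots,Y^k$ be the thick lines, and let $\deg P$ be the number of them through $P$. The claim and \eqref{eq:4} give
\[
2\le|\cA|-\sum_i(|\cA_i|-2)=2k-\sum_{P\in\cA}(\deg P-1).
\]
Let $n_1$ be the number of members of $\cP$ of degree one. Since $\deg P-1\ge\frac12\deg P$ when $\deg P\ge2$, the last sum is at least $\frac12(4k-n_1)$. Hence $n_1\ge4$.
\end{proof}

The \emph{support} of a flag cycle $c$ is the set of points $P$ such that $c$ is nonzero on some flag beginning with $P$. For such a point, let $\ord_c(P)$ be the largest $j$ for which all values $c(P,Y_2,\ldots,Y_a)$ lie in $\p_P^j$. The other points have order $\infty$.

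\begin{lemma}\label{lem:3}
Assume $a\ge2$. Let $c$ be a flag cycle of degree $d$, and let $P$ be a point of its support, of order $o$. The contraction by $P$ has a nonzero flag cycle $c'$ of degree $d-o$ with the following properties for every line $Y\supseteq P$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $Y$ is in the support of $c'$, then $Y$ contains a point of the support of $c$ other than $P$.
\item Suppose that $Y$ contains at most three points of the support of $c$, and that those other than $P$ have order at least $j$. Then $\ord_{c'}(Y)\ge j$.
\item If all values $c(P,Y,\ldots)$ lie in $\p_Y^{o+1}$, then $\ord_{c'}(Y)\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $\p_P^o/\p_P^{o+1}=\Sym^oQ_P\otimes\Sym(Q/Q_P)$. Define $c'(Y_2,\ldots,Y_a)$ by taking the class of $c(P,Y_2,\ldots,Y_a)$ and applying a fixed linear functional to the first factor. By the definition of $o$, the functional can be chosen so that $c'\ne0$. The relations \eqref{eq:3} at positions $2,\ldots,a-1$ show that $c'$ is a flag cycle.

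The relation at the first position reads
\[
c(P,Y,\ldots)=-\sum_{P'\subseteq Y,\ P'\ne P}c(P',Y,\ldots).
\]
This proves (i). In case (ii), Lemma~\ref{lem:1}(i) lets us choose variables for $R$ that include disjoint bases of $Q_P$ and of the spaces $Q_{P'}$ belonging to the other support points on $Y$. Every monomial of $c(P,Y,\ldots)$ has degree at least $j$ in the variables of these $Q_{P'}$. The same then holds for $c'(Y,\ldots)$. In case (iii), choose variables adapted to $Q_P\subseteq Q_Y$. A monomial in $\p_Y^{o+1}$ of degree exactly $o$ in the variables of $Q_P$ contains another variable of $Q_Y$.
\end{proof}

Distinct lines through $P$ share no other point. Therefore Lemma~\ref{lem:3}(i) and induction on $a$ show that the support of a nonzero flag cycle has at least $a$ points.

\begin{lemma}\label{lem:4}
Let $c$ be a nonzero flag cycle of degree $d$, and let $\cE$ be a set of at most $s$ points. Suppose that every point outside $\cE$ has order at least one, and that at most one of them has order exactly one. Then $d\ge a-s$.
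\end{lemma}

\begin{proof}
We use induction on $a$. Let $\cP$ be the set of support points outside $\cE$, so that $|\cP|\ge a-s$. If $\cP\ne\emptyset$, then $d\ge1$. This proves the lemma when $|\cP|\le1$, and in particular when $a=1$.

Assume $|\cP|\ge2$, and define thick lines with respect to $\cP$. At least two members of $\cP$ lie on at most one thick line. This is clear if there are no thick lines, and otherwise follows from Lemma~\ref{lem:2}. Choose such a point $P$ of order at least two, and let $c'$ be the cycle of Lemma~\ref{lem:3}.

Let $\cE'$ consist of the lines through $P$ that are thick or contain a member of $\cE$. Then $|\cE'|\le s+1$. Any other line through $P$ contains at most three support points, all in $\cP$. By Lemma~\ref{lem:3}(ii), its order for $c'$ is at least one, and is at least two unless it contains the point of order one. The latter happens for at most one line. Thus the induction hypothesis applies to $c'$ and $\cE'$, and gives
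\[
d-2\ge d-\ord_c(P)\ge(a-1)-(s+1).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Suppose that $c\ne0$, and define thick lines with respect to its support. By Lemma~\ref{lem:2}, some support point $P$ lies on at most one thick line. Put $o=\ord_c(P)\ge2$, and let $c'$ be the cycle of Lemma~\ref{lem:3}. It has degree $a-o$, and its matroid has rank $a-1$. By Lemma~\ref{lem:3}(ii), all but at most one of the points of $N/P$ have order at least two.

If $o\ge3$, then Lemma~\ref{lem:4} with $s=1$ gives $a-3\ge a-2$. If $o=2$, then the hypothesis along lines and Lemma~\ref{lem:3}(iii) show that every point of $N/P$ has order at least one. Lemma~\ref{lem:4} with $s=0$ now gives $a-2\ge a-1$. Both cases are impossible.
\end{proof}

\begin{remark}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The assumption $q\ge2$ is needed. For $q=1$, condition \eqref{eq:2} holds for the matroid of the vectors $\ell_e$. Lemma~\ref{lem:1} then fails for four pairwise independent vectors in a plane.
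\item Example~\ref{ex:1} shows that cycles of degree two with values in $\p_{Y_1}^2$ can exist in rank two. Hypothesis (ii) of Theorem~\ref{thm:4} is there to deal with them.
\end{enumerate}
\end{remark}

\section{Prime intersections in a Koszul complex}\label{sec:2}

Let $N$ be any matroid of rank $a$ on $E$, with closure operator $\cl$, and let $L\subseteq\FF^E$ be any subspace. Loops are allowed, and tightness is not assumed until Theorem~\ref{thm:4}. Fix a linear order on $E$, and list subsets in increasing order. For $0\le k\le a$, put
\[
\cK^k=\Lambda^{a-k}\FF^E\otimes R_k.
\]
We view an element $\alpha\in\cK^k$ as an alternating function $T\mapsto\alpha(T)\in R_k$ on $(a-k)$-tuples from $E$. The Koszul differential $\partial:\cK^k\to\cK^{k+1}$ is
\[
(\partial\alpha)(T)=\sum_{e\in E}\ell_e\,\alpha(e,T),
\]
where $\cK^{a+1}=0$. For a flat $Y$, define
\begin{equation}\label{eq:5}
\cK(Y)=\bigl\{\alpha:\alpha(T)\in\p_Y^{\rho(Y)+1-|T\cap Y|}\text{ for all }T\bigr\}.
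\end{equation}
This is the part of total degree $a$ in the $(\rho(Y)+1)$st power of the ideal of $\Lambda\FF^E\otimes R$ generated by $\FF^Y$ and $Q_Y$. In particular, it is a subcomplex.

For a chain $\sigma=(Y_1\subsetneq\cdots\subsetneq Y_p)$ of arbitrary flats, put $\cK(\sigma)=\bigcap_i\cK(Y_i)$. The empty chain gives $\cK$. Define
\[
\cC_p^k=\bigoplus_{|\sigma|=p}\cK(\sigma)^k\qquad(p\ge0).
\]
The simplicial boundary, which omits $Y_i$ with sign $(-1)^{i-1}$, gives a differential $\delta:\cC_p^k\to\cC_{p-1}^k$ that commutes with $\partial$. The space $\cK(Y)^0$ consists of the functions supported on the sets $T$ with $|T\cap Y|>\rho(Y)$. Hence
\begin{equation}\label{eq:6}
\delta\cC_1^0=\{\alpha\in\Lambda^a\FF^E:\alpha(B)=0\text{ for every basis $B$ of }N\}.
\end{equation}
This is the dual exterior form of \eqref{eq:1}. We now examine the two differentials in turn.

\begin{lemma}\label{lem:5}
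\begin{enumerate}[label=\textup{(\roman*)}]
\item Each complex $\cK(\sigma)$ is exact in degrees $k\ge1$. The kernel of $\partial$ on $\cK^0$ is $\Lambda^aL$, and its kernel on $\cK(Y)^0$ is $\Lambda^{\rho(Y)+1}L_Y\wedge\Lambda^{a-\rho(Y)-1}L$.
\item Let $p\ge0$. Suppose that $\alpha_k\in\cC_{p+k}^k$ for $0\le k\le a$, and that $\delta\alpha_k=\partial\alpha_{k-1}$ for $k\ge1$. Then $\partial(\alpha_0-\delta\beta)=0$ for some $\beta\in\cC_{p+1}^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Proceed up the chain $\sigma$ and then to $E$. At each step, extend the chosen basis of $L_{Y_i}$, extend the chosen basis of $Q_{Y_i}$, and lift the new vectors of the latter. This gives a basis of $\FF^E$ which contains, for each $i$, a basis of $\FF^{Y_i}$ made of a basis of $L_{Y_i}$ and lifts of a basis of $Q_{Y_i}$. Multigrade $\Lambda\FF^E\otimes R$ by this basis, giving each variable of $R$ the degree of its lift. Then $\partial$ is homogeneous, and each $\cK(Y_i)$ is a sum of whole multigraded components. Thus $\cK(\sigma)$ is a direct summand of the complex $\cK$.

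The complex $\Lambda\FF^E\otimes R$ is the tensor product of $\Lambda L$ with the Koszul complex on the variables of $R$. Its homology is therefore $\Lambda L$. A basis monomial of $\Lambda^aL$ lies in $\cK(Y_i)$ exactly when more than $\rho(Y_i)$ of its factors lie in $L_{Y_i}$. This proves (i).

For (ii), note that $\partial\alpha_a=0$. If $k\ge1$ and $\partial\alpha_k=0$, then (i) gives $\alpha_k=\partial\beta$ with $\beta\in\cC_{p+k}^{k-1}$. Replace $\alpha_{k-1}$ by $\alpha_{k-1}-\delta\beta$. The new element is killed by $\partial$ and has the same image under $\delta$. Descending induction on $k$ finishes the proof.
\end{proof}

By \eqref{eq:5}, the complex $(\cC^k_\bullet,\delta)$ is a direct sum of complexes $\cC(T)$, one for each $T\subseteq E$ with $|T|=a-k$.

\begin{lemma}\label{lem:6}
Let $k\ge1$, $|T|=a-k$ and $F=\cl(T)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $T$ is dependent, then $\cC(T)$ is exact.
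\item In all cases, $H_p(\cC(T))=0$ for $p\ge k$.
\item If $T$ is independent and $k\ge2$, then $H_{k-1}(\cC(T))$ embeds in the space of flag cycles $c$ of degree $k$ of the contraction by $F$ that satisfy $c(Y_1,\ldots,Y_k)\in\bigcap_{j<k}\p_{Y_j}^{j+1}$.
\end{enumerate}
On a cycle involving only flats that contain $F$, the map in \textup{(iii)} discards the chains through $F$ and reduces the other coefficients modulo $\p_F$.
\end{lemma}

\begin{proof}
Put $J(Y)=R_k\cap\p_Y^{\rho(Y)+1-|T\cap Y|}$. In $\cC(T)$, the coefficient of a chain $(Y_1,\ldots,Y_p)$ ranges over $\bigcap_iJ(Y_i)$. Let $\overline Y=\cl(Y\cup T)$. Since $\rho(\overline Y)\le\rho(Y)+|T\setminus Y|$, we have $J(Y)\subseteq J(\overline Y)$. Hence the chain map induced by $Y\mapsto\overline Y$ is defined on $\cC(T)$. So is its usual homotopy to the identity,
\[
(Y_1,\ldots,Y_p)\longmapsto\sum_{i=1}^p(-1)^{i-1}(Y_1,\ldots,Y_i,\overline Y_i,\ldots,\overline Y_p),
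\]
where sequences with a repeated member are zero. Thus $\cC(T)$ retracts, up to homotopy, onto its subcomplex of chains of flats containing $F$.

Let $\cD$ be the subcomplex of chains of flats properly containing $F$, including the empty chain. Let $\cD'\subseteq\cD$ be the part with coefficients in $J(F)$. Separating the chains through $F$ from the others identifies the retract with the mapping cone of $\cD'\to\cD$. Therefore $\cC(T)$ has the homology of $\cD/\cD'$.

If $T$ is dependent, then $J(F)=R_k$ and $\cD'=\cD$. If $T$ is independent, then $J(F)=R_k\cap\p_F$. The coefficients of $\cD/\cD'$ then form subspaces of $\Sym^k(Q/Q_F)$, and a flat of rank $j$ in $N/F$ imposes vanishing to order $j+1$. In particular $J(E)=0$. As $N/F$ has rank $k$, a chain of flats strictly between $F$ and $E$ has at most $k-1$ members. This proves (ii). The homology in degree $k-1$ is the kernel of $\delta$, which is defined by the relations \eqref{eq:3}. This proves (iii).
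\end{proof}

The first consequence uses only the bound on the length of chains.

\begin{proposition}\label{prop:1}
If $\omega\in\Lambda^aL$ vanishes on every basis of $N$, then
\[
\omega\in\sum_{Y}\Lambda^{\rho(Y)+1}L_Y\wedge\Lambda^{a-\rho(Y)-1}L,
\]
where $Y$ runs over the flats of $N$.
\end{proposition}

\begin{proof}
By \eqref{eq:6}, $\omega=\delta\alpha_0$ for some $\alpha_0\in\cC_1^0$. We construct $\alpha_k\in\cC_{k+1}^k$ with $\delta\alpha_k=\partial\alpha_{k-1}$. The element $\partial\alpha_{k-1}\in\cC_k^k$ is a $\delta$-cycle, because $\partial\omega=0$ when $k=1$ and $\partial^2=0$ when $k\ge2$. By Lemma~\ref{lem:6}(ii), it is a boundary. Lemma~\ref{lem:5}(ii) now lets us change $\alpha_0$ so that $\partial\alpha_0=0$, without changing $\delta\alpha_0$. The components of the new $\alpha_0$ have the required form by Lemma~\ref{lem:5}(i).
\end{proof}

For $\eta\in\Lambda^a\FF^E$ and a tuple $T$ of length $a-k$, put
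\[
\eta_T=\sum_{e_1<\cdots<e_k}\eta(e_1,\ldots,e_k,T)\,\ell_{e_1}\wedge\cdots\wedge\ell_{e_k}\in\Lambda^kQ.
\]

\begin{theorem}\label{thm:4}
Assume that $(N,L)$ is tight. Let $\eta\in\Lambda^a\FF^E$ satisfy the following conditions for every independent set $T$ of $N$, where $F=\cl(T)$.
\begin{enumerate}[label=\textup{(\roman*)}]
\item If $|T|=a-1$, then $\eta_T\in Q_F$.
\item If $|T|=a-2$, then the image of $\eta_T$ in $\Lambda^2(Q/Q_F)$ lies in $\sum_Y\Lambda^2(Q_Y/Q_F)$, where $Y$ runs over the flats of rank $a-1$ containing $F$.
\end{enumerate}
Then some $\omega\in\Lambda^aL$ agrees with $\eta$ on every basis of $N$.
\end{theorem}

\begin{proof}
Starting from $\alpha_0=\eta$, we construct $\alpha_k\in\cC_k^k$ with $\delta\alpha_k=\partial\alpha_{k-1}$ for $1\le k\le a$. Once this is done, Lemma~\ref{lem:5} gives $\eta-\delta\beta\in\Lambda^aL$ for some $\beta\in\cC_1^0$, and \eqref{eq:6} completes the proof.

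Let $k=1$. We have $(\partial\eta)(T)=\eta_T$. Define the $T$-component of $\alpha_1$ to be $\eta_T$, placed on the chain whose only member is $\cl(T)$. This is allowed by (i) if $T$ is independent. If $T$ is dependent, then \eqref{eq:5} imposes no condition. Clearly $\delta\alpha_1=\partial\eta$.

For $k\ge2$, the element $\partial\alpha_{k-1}\in\cC_{k-1}^k$ is a $\delta$-cycle, and we must show that it is a boundary. By Lemma~\ref{lem:6}, it suffices to show that the associated flag cycle vanishes for each independent $T$ with $|T|=a-k$. For $k\ge3$ this follows from Theorem~\ref{thm:3}, applied to the contraction by $F=\cl(T)$.

It remains to treat $k=2$. Use a bar for reduction modulo $Q_F$. For a flat $Y\supseteq F$ of rank $a-1$, put
\[
\theta_Y=\sum_{e\in Y\setminus F}\overline{\eta_{(e,T)}}\otimes\overline{\ell_e}.
\]
By (i), $\theta_Y\in\overline{Q_Y}\otimes\overline{Q_Y}$. By the choice of $\alpha_1$, the value at $Y$ of the flag cycle is the image of $\theta_Y$ in $\Sym^2\overline Q$. The sets $Y\setminus F$ partition $E\setminus F$, so
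\[
\sum_Y\theta_Y=\sum_{e',e}\eta(e',e,T)\,\overline{\ell_{e'}}\otimes\overline{\ell_e}.
\]
The right side is the image of $\overline{\eta_T}$ under $u\wedge u'\mapsto u\otimes u'-u'\otimes u$. By (ii), it equals $\sum_Y\theta'_Y$, where $\theta'_Y$ is a sum of such differences with $u,u'\in\overline{Q_Y}$. Lemma~\ref{lem:1}(ii), applied to the contraction by $F$, gives $\theta_Y=\theta'_Y$ for every $Y$. Hence each $\theta_Y$ maps to zero in $\Sym^2\overline Q$.
\end{proof}

\section{Representable matroids and polymatroidal ideals}\label{sec:3}

We now apply these results to partitions into bases. Let $V$ be an $\FF$-vector space of dimension $r\ge1$. Let $(v_e)_{e\in E}$ be a family that can be partitioned into $m\ge3$ bases, and put $q=m-1$. Let $M$ be its matroid, with rank function $\rk$.

The independent sets of the $j$-fold union $M^j$ are the unions of $j$ independent sets of $M$. Write $\rk_j$ for its rank function, and put $\nu(X)=|X|-\rk_q(X)$. The matroid union theorem \cite[Section~11.3]{Oxley} states that
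\begin{equation}\label{eq:7}
\nu(X)=\max_{X'\subseteq X}\bigl(|X'|-q\rk(X')\bigr).
\end{equation}
Let $N$ be the dual of $M^q$. It has rank $r$, and its bases are the sets whose complement is a disjoint union of $q$ bases of $M$. Its rank function is
\begin{equation}\label{eq:8}
\rho(Y)=r-\nu(E\setminus Y).
\end{equation}
Set
\[
L=\{(h(v_e))_{e\in E}:h\in V^*\},\qquad C_X=\Bigl\{\gamma\in\FF^X:\sum_{e\in X}\gamma_ev_e=0\Bigr\}.
\]
Then $\Lambda^rL$ is spanned by the function $\det(v_B)$, for a fixed determinant on $V$. The space $Q=\FF^E/L$ is dual to $C_E$, with $\ell_e(\gamma)=\gamma_e$, and the annihilator of $C_X$ is $Q_{E\setminus X}$.

\begin{lemma}\label{lem:7}
The pair $(N,L)$ is tight.
\end{lemma}

\begin{proof}
Let $X=E\setminus Y$. We have $\dim L_Y=r-\rk(X)$ and $|E|=(q+1)r$. By \eqref{eq:8}, the inequality in \eqref{eq:2} is equivalent to $\nu(X)\ge|X|-q\rk(X)$, which holds by \eqref{eq:7}. If $Y$ is a flat of $N$, then $X$ is a union of circuits of $M^q$. Thus $\nu(X')<\nu(X)$ for all $X'\subsetneq X$, and the maximum in \eqref{eq:7} is attained at $X$.
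\end{proof}

\begin{proposition}\label{prop:2}
Let $f$ be an $\FF$-valued function on the $r$-subsets of $E$. Suppose that, in each partition of $E$ into bases, all members have the same value of $f$. Then $\eta(B)=f(B)\det(v_B)$ satisfies conditions \textup{(i)} and \textup{(ii)} of Theorem~\ref{thm:4}.
\end{proposition}

\begin{proof}
Let $T$ be independent in $N$, with $|T|=r-k$ and $k\in\{1,2\}$. Put $A=E\setminus T$ and $b=(q-1)r$. The set $A$ contains $q$ disjoint bases and has $qr+k$ elements. Hence $M^{q-1}|A$ has rank $b$, and $\dim C_A=b+k$.

Let $\varphi\in\Lambda^kC_A^*$ be the restriction of $\eta_T$. After choosing an isomorphism $\Lambda^{b+k}C_A^*\cong\FF$, the map $\xi\mapsto\varphi\wedge\xi$ is a linear functional on $\Lambda^bC_A^*$. It is therefore an element $\omega\in\Lambda^bC_A\subseteq\Lambda^b\FF^A$. Its coordinate at a $b$-subset $G\subseteq A$ is
\[
\omega(G)=\varphi\wedge\bigwedge_{e\in G}\ell_e.
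\]

We claim that $\omega(G)=0$ for every basis $G$ of $M^{q-1}|A$. Write $G$ as a disjoint union of bases $B_2,\ldots,B_q$ of $M$. The claim is clear if the forms $\ell_e$, $e\in G$, are dependent on $C_A$. Otherwise their common kernel $C_{A\setminus G}$ has a basis $\gamma_1,\ldots,\gamma_k$, and we must show that $\varphi(\gamma_1,\ldots,\gamma_k)=0$. For a $k$-subset $H\subseteq A\setminus G$, let $g_H$ be the corresponding maximal minor of the matrix with rows $\gamma_i$. Then
\[
\varphi(\gamma_1,\ldots,\gamma_k)=\sum_Hg_H\,f(H\cup T)\det(v_H,v_T).
\]
If $g_H\ne0$, then no nonzero relation is supported on the $r$-set $B_1=A\setminus(G\cup H)$, so $B_1$ is a basis. If also $\det(v_H,v_T)\ne0$, then $H\cup T,B_1,B_2,\ldots,B_q$ is a partition into bases. In that case $f(H\cup T)=f(B_2)$. By multilinearity, the sum therefore equals
\[
f(B_2)\det\Bigl(\sum_e\gamma_{1,e}v_e,\ldots,\sum_e\gamma_{k,e}v_e,\ v_T\Bigr)=0.
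\]
This proves the claim.

Apply Proposition~\ref{prop:1} to the matroid $M^{q-1}|A$ and the subspace $C_A\subseteq\FF^A$. It gives $\omega=\sum_X\omega_X$, where $X\subseteq A$ and $\omega_X$ is a sum of products having at least $\rk_{q-1}(X)+1$ factors in $C_X$. Let $\varphi=\sum_X\varphi_X$ be the corresponding decomposition under $\Lambda^bC_A\cong\Lambda^kC_A^*$.

Fix $X$, and extend a basis of $C_X$ to a basis of $C_A$. Each basis monomial occurring in $\omega_X$ omits $k$ basis vectors. It corresponds, up to a scalar, to the product of their dual vectors. The number of omitted vectors in $C_X$ is at most
\[
|X|-\rk(X)-\rk_{q-1}(X)-1\le\nu(X)-1.
\]
The duals of the other omitted vectors vanish on $C_X$. They are thus restrictions of elements of $Q_Y$, where $Y=\cl(E\setminus X)$ is a flat of $N$ containing $F=\cl(T)$. By \eqref{eq:8}, their number is at least
\[
k+1-\nu(X)=\rho(Y)-\rho(F)+1.
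\]
Now pass from $C_A^*=Q/Q_T$ to $Q/Q_F$. The terms $\varphi_X$ with $Y=F$ become zero, and those with $Y=E$ were already zero. For $k=1$ nothing remains, which gives (i). For $k=2$ the remaining terms lie in $\Lambda^2(Q_Y/Q_F)$ with $\rho(Y)=r-1$, which gives (ii).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:2}]
We may assume $V\ne0$. Use induction on the number $m$ of bases in a partition. There is nothing to prove for $m\le2$, so let $m\ge3$. Call two partitions equivalent if they are connected by moves. Two partitions with a common member $B$ are equivalent, by the induction hypothesis for $E\setminus B$.

Fix an equivalence class. Put $f(B)=1$ if $B$ belongs to a partition in this class, and $f(B)=0$ otherwise. By the previous paragraph, $f$ is $1$ on all members of a partition in the class, and $0$ on all members of any other partition. Lemma~\ref{lem:7}, Proposition~\ref{prop:2} and Theorem~\ref{thm:4} give a scalar $\lambda\in\FF$ with
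\[
f(B)\det(v_B)=\lambda\det(v_B)\qquad\text{for every basis $B$ of }N.
\]
Every member of a partition is a basis of both $M$ and $N$. Hence $f$ takes the value $\lambda$ on all members of all partitions. The chosen class is nonempty, so $\lambda=1$, and every partition belongs to it.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $V_1,\ldots,V_n$ represent $I$, and put $V=\sum_iV_i$, so that $\dim V=d$. After extending scalars, we may assume that $\FF$ is infinite. The toric ideal is spanned by the binomials $y_{w_1}\cdots y_{w_m}-y_{w'_1}\cdots y_{w'_m}$ with $w_1\cdots w_m=w'_1\cdots w'_m$. Fix such a binomial, and write the common product as $x^{\mathbf a}$.

Let $E$ be a disjoint union of sets $E_i$ with $|E_i|=a_i$. For $B\subseteq E$, put $w(B)=\prod_ix_i^{|B\cap E_i|}$. We will choose a vector $v_e\in V_i$ for each $e\in E_i$. For any such choice, a basis $B$ satisfies $w(B)\in\cG(I)$. Conversely, suppose $w(B)\in\cG(I)$. Rado's theorem \cite[Section~11.2]{Oxley} says that a family of subspaces has linearly independent representatives if every $j$ of its members span a space of dimension at least $j$. Thus $\det(v_B)$ is a nonzero polynomial in the chosen vectors. Since $\FF$ is infinite, we can make all these determinants nonzero at once. Then $B$ is a basis if and only if $w(B)\in\cG(I)$.

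The two factorizations of $x^{\mathbf a}$ now lift to partitions of $E$ into bases. Theorem~\ref{thm:2} connects them by moves. Each move changes the associated monomial in the variables $y_w$ by a multiple of a quadratic binomial of the toric ideal. Hence these quadrics generate it. For a matroid represented by vectors, take $V_i$ to be the span of the $i$th vector.
\end{proof}

\begin{corollary}\label{cor:1}
Let $I_1,\ldots,I_t\subseteq S$ be polymatroidal ideals representable over a common field, and put $I=I_1\cdots I_t$. Then the toric ideal of $I$ is generated by quadrics. The defining ideal of the Rees algebra $\bigoplus_{s\ge0}I^s$ in $S[y_w:w\in\cG(I)]$ is generated in bidegrees $(1,1)$ and $(0,2)$, where $\deg x_i=(1,0)$ and $\deg y_w=(0,1)$.
\end{corollary}

\begin{proof}
The ideal $I$ is polymatroidal \cite[Theorem~5.3]{ConcaHerzog}. Its rank function is $\sum_j\rk_{I_j}$, so it is represented by the direct sums of the representing subspaces. Thus Theorem~\ref{thm:1} applies. Polymatroidal ideals are of fiber type \cite{HHV}. This means that the ideal of the Rees algebra is generated by the toric ideal and the relations of the symmetric algebra. The latter are generated in bidegree $(1,1)$, because $I$ has a linear resolution \cite{ConcaHerzog}.
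\end{proof}

\begin{corollary}\label{cor:2}
Let $\kk$ be algebraically closed, of any characteristic. Let $X$ be the closure of a $(\kk^*)^n$-orbit in a product of Grassmannians of subspaces of $\kk^n$, for instance in a Grassmannian or a partial flag variety. In the Segre--Pl\"ucker embedding, the homogeneous ideal of $X$ is generated by linear and quadratic forms.
\end{corollary}

\begin{proof}
Let $I_1,\ldots,I_t$ be the basis ideals of the matroids of the subspaces that make up a point of the orbit. On the orbit, each coordinate is zero or a nonzero multiple of a minimal generator of $I_1\cdots I_t$, and every generator occurs. Modulo linear forms, and after rescaling the coordinates, the ideal of $X$ is therefore the toric ideal of this product. Apply Corollary~\ref{cor:1}.
\end{proof}

\begin{remark}
\begin{enumerate}[label=\textup{(\roman*)}]
\item The representation enters through the function $f(B)\det(v_B)$ and the Koszul complex. We do not prove White's conjecture for nonrepresentable matroids.
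\item Theorem~\ref{thm:1} cannot be improved to the existence of a quadratic Gr\"obner basis, since the Fano matroid is binary \cite{BCLLM,DFMR}. We make no claim about the Koszul property, which lies between the two.
\end{enumerate}
\end{remark}

Corollary~\ref{cor:1} concerns the product of several ideals. One may ask whether their generators can also be kept separate, as in the fiber ring of a multi-Rees algebra. Our last result shows that this fails even for a matroid and one of its quotients.

\begin{proposition}\label{prop:3}
There are a binary matroid of rank $6$ on $13$ elements and a quotient of it of rank $1$, with basis ideals $I$ and $I'$, such that the defining ideal of
\[
\kk[wt_1,\ w't_2:w\in\cG(I),\ w'\in\cG(I')]
\]
is not generated by quadrics.
\end{proposition}

\begin{proof}
Let $O$ be the set of eight vectors of odd weight in $U=\FF_2^4$. A $4$-subset of $O$ is dependent exactly when its sum is zero. The sum of all of $O$ is zero, so the complement in $O$ of a basis is a basis. Choose a basis $\{o,g_1,g_2,g_3\}\subseteq O$, and put
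\[
G=O\setminus\{o\},\qquad u_1=g_1,\qquad u_2=g_1+o.
\]
In $U\oplus\FF_2p_1\oplus\FF_2p_2$, let $K_j=\{p_j,p'_j,p_j+u_j\}$, where $p'_j$ is a second copy of $p_j$. Our matroid is that of $G\cup K_1\cup K_2$. The quotient is given by the sum of the last two coordinates, so its bases are the singletons in $K_1\cup K_2$.

Consider the partitions of the ground set into two bases $B_1,B_2$ and an element $e\in K_1\cup K_2$. They give cubic monomials with the same image. It suffices to show that $e$ can lie in either $K_j$, and that no quadratic relation moves it from one to the other.

Let $J_1=\{g_2,g_3,o+g_1+g_2\}$ and $J_2=\{g_1,g_2,g_3\}$. Both $J_j\cup\{o\}$ and $J_j\cup\{u_j\}$ are bases of $U$. Hence
\[
B_1=J_j\cup\{p_j,\ p_j+u_j,\ p_{3-j}\},\qquad B_2=(G\setminus J_j)\cup\{p'_1,p'_2\}
\]
are bases, and the remaining element lies in $K_{3-j}$. So both cases occur.

Suppose that a quadratic relation moves $e$ to the other set $K_j$. After relabeling the bases, the unique circuit in $B_1\cup\{e\}$ meets both $K_1$ and $K_2$. Its vectors add up to zero, so it meets each $K_j$ in exactly two elements. These are not the parallel pair, and so their sum is $u_j$. It follows that $o=u_1+u_2$ lies in the span of $G\setminus B_2$. On the other hand, the basis $B_2$ meets each $K_j$, now in exactly one element. Thus $B_2\cap G$ is a basis of $U$. Its complement $(G\setminus B_2)\cup\{o\}$ in $O$ is then a basis as well, a contradiction.
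\end{proof}

\end{document}
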